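\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Rm}{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\bP}{\vec{\Phi}}
\newcommand{\bbe}{\vec{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Sharp lower bounds for the Willmore and frame energies of tori: the 2-lobe conjecture in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\it We bound the Willmore energy and the frame energy of a torus immersed in $\R^m$, $m\geq3$, in terms of its reduced conformal modulus $a+ib$. For $1\le b\le\sqrt3$ the Willmore energy is at least $\pi^2(b+1/b)$, and for $b>\sqrt3$ it is at least that of the 2-lobed Delaunay torus of modulus $ib$. Equality holds only for $a=0$ and for the M\"obius images of a product of circles, respectively of that Delaunay torus. This proves the 2-lobe conjecture in every codimension. For the frame energy we show that the bound $\pi^2(b+1/b)$ holds, with rigidity, on the whole moduli space.}
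\medskip

\noindent{\bf Math. Class.} 49Q10, 53A31, 53C42, 58E30.

\section{Introduction}

The aim of this paper is to determine how much a torus in $\R^m$, $m\ge3$, has to bend in order to be conformally long. We first recall the two energies involved.

Let $\bP:\T^2\to\R^m$ be a smooth immersion, with induced metric $g$ and mean curvature vector $\vec H$ (half the trace of the second fundamental form). Let $\bbe=(\bbe_1,\bbe_2)$ be a positive orthonormal tangent frame along $\bP$. The \emph{Willmore energy} and the \emph{frame energy} of Mondino and Rivi\`ere \cite{MR} are
\[
W(\bP):=\int_{\T^2}|\vec H|^2\,dvol_g,\qquad \F(\bP,\bbe):=\frac14\int_{\T^2}|d\bbe|^2\,dvol_g .
\]
By the Gauss--Bonnet theorem,
\be\label{eq:split}
\F=W+\F_T,\qquad \F_T(\bP,\bbe):=\frac12\int_{\T^2}|\bbe_1\cdot d\bbe_2|^2\,dvol_g\ge0 .
\ee
By uniformization we may assume that $\bP$ is a conformal immersion of
\be\label{eq:torus}
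\Sigma_{a,b}:=\R^2/2\pi\big(\Z(1,0)+\Z(a,b)\big),\qquad |a|\le\tfrac12,\quad b>0,\quad a^2+b^2\ge1 .
\ee

The main lower bound of \cite{MR} is $\F\ge2\pi^2$. It is now a consequence of the Willmore conjecture $W\ge2\pi^2$, proved by Marques and Neves \cite{MN} for $m=3$ and very recently by Ni and Wang \cite{NW} for all $m$. Earlier, Li and Yau \cite{LY} had shown that $W\ge2\pi^2/b$, which covers $b\le1$, and Montiel and Ros \cite{MoRo} had enlarged this region.

The value $2\pi^2$ is attained only in the square class. In the other rectangular classes the expected minimizers of $W$ are tori of revolution in $S^3\subset\C^2$,
\be\label{eq:rot}
F(x,y)=\Big(r(y)\,e^{ix},\ \sqrt{1-r(y)^2}\;e^{i\psi(y)}\Big).
\ee
The \emph{homogeneous tori} correspond to $r^2=1/(1+b^2)$ and $\psi=y/b$, and have $W=\pi^2(b+1/b)$. The \emph{Delaunay surfaces} that we need correspond to the smooth nonconstant solutions of
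\be\label{eq:Del}
r'^2=r^2(1-r^2)-h^2(1+cr^2)^2,\qquad \psi'=\frac{h(1+cr^2)}{1-r^2},\qquad c,h>0 .
\ee
They are conformally parametrized and have constant mean curvature $ch$. If $r$ has least period $\pi b$ and $\psi$ increases by $\pi$ over a period, then \eqref{eq:rot} is an embedding of $\Sigma_{0,b}$, called a \emph{2-lobed Delaunay torus}.

\begin{Prop}\label{prop:Del}
A 2-lobed Delaunay torus of modulus $ib$ exists if and only if $b>\sqrt3$, and then the pair $(c,h)$ is unique. Let $F_b$ be this torus if $b>\sqrt3$, and the homogeneous torus if $1\le b\le\sqrt3$. The function
\[
w(b):=W(F_b)
\]
is continuous and strictly increasing on $[1,\infty)$, and $w(b)<\pi^2(b+1/b)$ for $b>\sqrt3$.
\end{Prop}

This description of the family is known (see \cite{AL}, \cite{KSS} and \cite[Section 2]{HP}); we include a proof in Appendix A. Moreover $w(b)\to8\pi$ as $b\to\infty$, see Remark \ref{rem:8pi}. The \emph{2-lobe conjecture}, as stated by Heller and Pedit \cite{HP}, asserts that $F_b$ minimizes $W$ among the conformal immersions of $\Sigma_{0,b}$ into $\R^3$. Our main result proves it, and allows any codimension and any $a$.

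\begin{Th}\label{thm:W}
Let $m\ge3$, $b\ge1$, and let $\bP:\Sigma_{a,b}\to\R^m$ be a smooth conformal immersion. Then
\be\label{eq:main}
W(\bP)\ge w(b).
\ee
In particular $W(\bP)\ge\pi^2(b+1/b)$ if $1\le b\le\sqrt3$. Equality holds in \eqref{eq:main} if and only if $a=0$ and, up to a translation of $\Sigma_{0,b}$ and a M\"obius transformation of $\R^m\cup\{\infty\}=S^m$, the immersion is $F_b$.
\end{Th}

By \eqref{eq:split} it follows that $\F\ge w(b)+\F_T$, where $w(b)>2\pi^2$ for $b>1$. Also, if $2\pi^2\le w_0<8\pi$, then $W\le w_0$ implies $b\le w^{-1}(w_0)$. This is the optimal form, for tori, of the compactness of conformal classes below $8\pi$ proved in \cite{KLi} and \cite{Riv}.

\begin{Rm}
Ndiaye and Sch\"atzle \cite{NS1}, \cite{NS2} proved that $F_b$ minimizes in its conformal class when $b$ is sufficiently close to $1$, depending on $m$. The threshold $\sqrt3$ appears in the stability analysis of Kuwert and Lorenz \cite{KL}. The case $m=3$ of Theorem \ref{thm:W} is asserted in the preprint \cite{HHN}, by a different strategy whose extension to higher codimension is left conditional there. Our proof uses none of these results, nor the theorems of \cite{MN} and \cite{NW}.
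\end{Rm}

Unlike $W$, the frame energy tends to infinity with $b$. In \cite[Proposition 2]{MR} it is bounded below by $\pi^2(b+1/b)$ times a factor which is smaller than $1$ unless $a=0$. Our second result removes this factor.

\begin{Th}\label{thm:F}
Let $(a,b)$ be as in \eqref{eq:torus} and set $s:=|a|(1-|a|)$. For every smooth conformal immersion $\bP:\Sigma_{a,b}\to\R^m$ and every frame $\bbe$,
\be\label{eq:F}
\F(\bP,\bbe)\ge\pi^2\Big(b+\frac1b+\frac{s^2}{b^3}\Big)+\frac16\F_T(\bP,\bbe).
\ee
One has $\F=\pi^2(b+1/b)$ if and only if $a=0$, $m\ge4$, $\bP=(e^{ix},be^{iy/b})$ up to isometries and dilations, and $\bbe$ is a constant rotation of the coordinate frame.
\end{Th}

Let us describe the proof of Theorem \ref{thm:W}. From Ni and Wang \cite{NW} we take the idea of viewing the torus in $S^m$ and replacing it by the centres and radii of the curves $y=\mathrm{const}$. They do this in one M\"obius gauge, and relate the resulting curve to $W$ through the Gauss map. We let the gauge move with $y$, by an amount governed by a parameter $\e\in[0,1]$. This bounds $W$ below by a first order functional of a closed curve, with no loss on the tori $F_b$. A fixed point argument then selects $\e$ and the initial gauge so that the radius runs four times through its whole range. After a rearrangement, what remains is a one-dimensional problem which can be solved exactly.

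Two problems are left open. For $a\neq0$ the inequalities $W\ge w(b)$ and $\F\ge\pi^2(b+1/b)$ are strict, and we do not determine the infimum of either energy in such a class. For $W$ and $m=3$, see \cite{HN} and \cite{HP} for partial results and a conjecture.

The paper is organized as follows. Section \ref{sec:curve} reduces $W$ to a functional of curves, Section \ref{sec:gauge} fixes the gauge, and Section \ref{sec:1D} solves the one-dimensional problem. The two theorems are proved in Section \ref{sec:proofs}. The appendices contain the computations on Delaunay tori and two lemmas of real analysis.

\section{A lower bound for the Willmore energy by a functional of closed curves}\label{sec:curve}

By stereographic projection we replace $\bP$ by a conformal immersion $F:\Sigma_{a,b}\to S^m\subset\R^{m+1}$. Write $|F_x|=|F_y|=e^{\la}$ and let $H$ be the mean curvature vector in $S^m$, so that
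\[
\Delta F=2e^{2\la}(H-F),\qquad W=\int(1+|H|^2)\,e^{2\la}\,dx\,dy .
\]
We denote by $\Av$ the average over $x\in[0,2\pi]$. It maps functions on $\Sigma_{a,b}$ to $2\pi b$-periodic functions of $y$. Let $B$ be the open unit ball of $\R^{m+1}$. On $\R\times\R^{m+1}$ we use the Minkowski product $\ip{(v_0,V)}{(v_0,V)}=-v_0^2+|V|^2$. The map $\zeta\mapsto(1,\zeta)/\sqrt{1-|\zeta|^2}$ identifies $B$ with hyperbolic space.

\subsection{The Li--Yau inequality with a moving centre}

For constant $\zeta$, the next lemma is the bound of the conformal area by $W$ from \cite{LY}. The proof is the computation behind Simon's monotonicity formula \cite{Sim}.

\begin{Lm}\label{lem:LY}
Let $\zeta:\R/2\pi b\Z\to B$ be smooth and set $D:=1-\zeta(y)\cdot F(x,y)$. Then
\be\label{eq:LY}
W\ge\int_{\Sigma_{a,b}}\left[\frac{(1-|\zeta|^2)e^{2\la}}{D^2}-\frac{\zeta'\cdot F_y}{D}-\frac{(\zeta\cdot F_y)(\zeta'\cdot F)}{D^2}\right]dx\,dy .
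\ee
\end{Lm}

\begin{proof}
Let $\zeta^\perp$ be the component of $\zeta$ orthogonal to $F,F_x,F_y$. By conformality,
\[
|\zeta\cdot\nabla F|^2=e^{2\la}\big(|\zeta|^2-(1-D)^2-|\zeta^\perp|^2\big).
\]
Therefore
\begin{align*}
\operatorname{div}\frac{\zeta\cdot\nabla F}{D}={}&e^{2\la}\Big[1+|H|^2-\Big|H-\frac{\zeta^\perp}{D}\Big|^2-\frac{1-|\zeta|^2}{D^2}\Big]\\
&+\frac{\zeta'\cdot F_y}{D}+\frac{(\zeta\cdot F_y)(\zeta'\cdot F)}{D^2}.
\end{align*}
Integrate over the torus.
\end{proof}

\subsection{A family of centre curves}

The following centres interpolate between the centre of mass ($\e=0$) and the conformal barycentre of Douady and Earle \cite{DE} ($\e=1$).

\begin{Lm}\label{lem:centre}
For every $y$ and every $\e\in[0,1]$ there is a unique $U=U(y)\in B$ with
\be\label{eq:centre}
\Av\,\frac{F-U}{1-\e\,U\cdot F}=0 .
\ee
It depends smoothly on $y$, on $\e$, and on any parameter on which $F$ depends smoothly.
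\end{Lm}

\begin{proof}
For $\e=0$ the solution is $U=\Av F$, and it is nondegenerate. For $\e>0$ consider on hyperbolic space the function
\[
\beta(\xi):=\Av\log\frac{1-\sqrt\e\,\xi\cdot F}{\sqrt{1-|\xi|^2}},\qquad\xi\in B .
\]
Along a unit speed geodesic the integrand has the form $\log(\alpha_1e^t+\alpha_2e^{-t})$ with $\alpha_i\ge0$. Both coefficients are positive except for at most two values of $F$, hence for all but finitely many $x$. So $\beta$ has positive definite Hessian and tends to $+\infty$ along every geodesic ray. It therefore has exactly one critical point, which is nondegenerate.

With $D=1-\sqrt\e\,\xi\cdot F$, the critical point equation is $\Av(\sqrt\e F/D)=\xi/(1-|\xi|^2)$. Equation \eqref{eq:centre} for $U=\xi/\sqrt\e$ is $\Av(\sqrt\e F/D)=\xi\,\Av(1/D)$. Taking the scalar product with $\xi$ shows that each of them implies $\Av(1/D)=1/(1-|\xi|^2)$, so they are equivalent. Finally $|U|<1$, because $U$ is a weighted mean of the nonconstant map $F(\cdot,y)$. Smoothness follows from the implicit function theorem.
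\end{proof}

We call $U$ the \emph{$\e$-centre curve} of $F$. For any smooth curve $U:\R/2\pi b\Z\to B$ and any $\e\in[0,1]$ we set
\[
r:=\sqrt{1-|U|^2},\qquad M:=\max\{r^2,\ |U'|^2+r'^2\},
\]
\be\label{eq:J}
J_\e(U):=(1-\e)\int_0^{2\pi b}\frac{M+\e\,r'^2}{(1-\e+\e r^2)^2}\,dy .
\ee
For $\e=0$ the next estimate is contained in the proof of \cite[Proposition 2.2]{NW}.

\begin{Prop}\label{prop:av}
If $U$ is the $\e$-centre curve of $F$, then
\be\label{eq:av}
W\ge2\pi J_\e(U).
\ee
Suppose that equality holds, that $|U'|^2+r'^2\equiv r^2$, and that $0$ lies in the convex hull of $U$. Then $a=0$ and
\[
F=U(y)+r(y)(A_1\cos x+A_2\sin x),
\]
where $A_1,A_2$ are constant orthonormal vectors orthogonal to every $U(y)$.
\end{Prop}

\begin{proof}
Apply Lemma \ref{lem:LY} with $\zeta=\e U$, and put
\[
\eta:=\frac{(1,\zeta)}{\sqrt{1-|\zeta|^2}},\qquad N:=\frac{\sqrt{1-|\zeta|^2}}{D}\,(1,F),\qquad\Gamma:=\Av N,\qquad\Psi:=N-\Gamma .
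\]
Then $\ip NN=0$ and $\ip N\eta=\ip\Gamma\eta=-1$. Thus $\Psi$ lies in $\eta^\perp$, where the Minkowski product is positive definite. By \eqref{eq:centre},
\[
\Gamma=\kappa\,(1,U),\qquad\kappa=\frac{\sqrt{1-|\zeta|^2}}{1-\zeta\cdot U},\qquad \Av\ip\Psi\Psi=-\ip\Gamma\Gamma=\rho^2,\quad\rho:=\kappa r .
\]
Since $(\Gamma,\rho)=\kappa(1,U,r)$ is a null vector in one more dimension, we have $\ip{\Gamma'}{\Gamma'}+\rho'^2=\kappa^2(|U'|^2+r'^2)$.

The first term in \eqref{eq:LY} equals both $\ip{N_x}{N_x}$ and $\ip{N_y}{N_y}$. Call $S(y)$ its average in $x$, and let $\delta(y):=\Av\ip\Psi{\eta'}^2\ge0$. Wirtinger's inequality in $\eta^\perp$ gives
\be\label{eq:S1}
S=\Av\ip{\Psi_x}{\Psi_x}\ge\rho^2=\kappa^2r^2 .
\ee
Next write $\Psi_y=\Xi+\ip\Psi{\eta'}\eta$, where $\Xi\in\eta^\perp$. From $\rho\rho'=\Av\ip\Psi\Xi$ and the Cauchy--Schwarz inequality we get $\Av\ip\Xi\Xi\ge\rho'^2$. Hence
\be\label{eq:S2}
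S+\delta=\ip{\Gamma'}{\Gamma'}+\Av\ip\Xi\Xi\ge\kappa^2(|U'|^2+r'^2).
\ee
Together, \eqref{eq:S1} and \eqref{eq:S2} give $S+\delta\ge\kappa^2M$.

The other two terms in \eqref{eq:LY} add up to $-\mathcal B((1,F),(1,\zeta))$, where
\[
\mathcal B(N,\eta):=-\frac{\ip{N_y}{\eta'}}{\ip N\eta}+\frac{\ip{N_y}\eta\ip N{\eta'}}{\ip N\eta^2}.
\]
This expression does not change if either argument is multiplied by a positive function. When $\ip N\eta=-1$ it equals $\ip{N_y}{\eta'}-\ip N{\eta'}^2$. It follows that
\[
-\Av\,\mathcal B(N,\eta)=\delta-\mathcal B(\Gamma,\eta),
\]
which supplies the $\delta$ needed in \eqref{eq:S2}. So the average in $x$ of the integrand of \eqref{eq:LY} is at least
\[
\kappa^2M-\mathcal B\big((1,U),(1,\e U)\big)=\frac{(1-\e^2|U|^2)M-\e(1-\e|U|^2)|U'|^2-\e^2r^2r'^2}{(1-\e|U|^2)^2}.
\]
Since $|U'|^2\le M-r'^2$, the numerator is at least $(1-\e)(M+\e r'^2)$. This proves \eqref{eq:av}.

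Under the further assumptions, $\delta=0$ and both \eqref{eq:S1} and \eqref{eq:S2} are equalities. So $\Psi$ is a first harmonic in $x$ and $\Psi_y=(\rho'/\rho)\Psi$. That is, $\Psi=\rho\,(A_1\cos x+A_2\sin x)$ with constant vectors $A_i$. The Fourier modes in $x$ of the identity $\ip NN=0$ show that the $A_i$ are orthonormal and orthogonal to every $(1,U(y))$. They are then orthogonal to $(1,0)$ too, and the formula for $F$ follows. Invariance under $2\pi(a,b)$ forces $a\in\Z$, that is $a=0$.
\end{proof}

\section{The choice of the M\"obius gauge}\label{sec:gauge}

We say that a continuous function \emph{covers its range $n$ times} if it takes every value strictly between its minimum and its maximum at least $n$ times. Constants do so for every $n$. We say that $\e\in[0,1)$ is \emph{stationary} for a function $t\mapsto J_t$ if the derivative vanishes at $\e$, or if $\e=0$ and the derivative there is nonpositive.

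The next proposition combines Hersch's balancing \cite{Her} with a condition modelled on Bonnesen's minimal annulus \cite{Bon}.

\begin{Prop}\label{prop:gauge}
After composing $F$ with a M\"obius transformation, there is $\e\in[0,1)$ such that the $\e$-centre curve $U$ has the following properties.
\begin{enumerate}
\item[(i)] Either $U$ passes through $0$, or $\int U\,d\varpi=0$ for a probability measure $\varpi$ of full support.
\item[(ii)] The radius $r$ covers its range four times.
\item[(iii)] The value $\e$ is stationary for $t\mapsto J_t(U)$, the curve $U$ being kept fixed.
\end{enumerate}
\end{Prop}

\begin{proof}
For $p\in B$ let $F^p$ be the image of $F$ under the Lorentz boost which sends $(1,p)/\sqrt{1-|p|^2}$ to $(1,0)$. Let $U=U^{p,\e}$ be the $\e$-centre curve of $F^p$, and $r=r^{p,\e}$ its radius.
\smallskip

\emph{Step 1: there is $p_0\in(0,1)$ such that $U^{p,\e}(y)\cdot p<0$ for $|p|=p_0$ and all $\e,y$.}
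For $\eta=(1,\zeta)/\sqrt{1-|\zeta|^2}$ put $\Gamma:=-\Av\big[(1,F)/\ip{(1,F)}\eta\big]$. This construction commutes with Lorentz transformations. The time components satisfy
\[
\frac{\Gamma_0}{\eta_0}=\Av\,\frac{1-|\zeta|^2}{1-\zeta\cdot F}.
\]
The integrand is at most $2$. Along any convergent sequence $(y,\zeta)$ with $|\zeta|\to1$, it tends to $0$ for all but finitely many $x$. So there is $p_0$ such that $\Gamma_0<\eta_0$ whenever $\eta_0\ge(1-p_0^2)^{-1/2}$.

Now let $|p|=p_0$, and take the vectors $\eta$ and $\Gamma$ of the proof of Proposition \ref{prop:av} for $F^p$. Their time components in the original frame satisfy
\[
\eta_0=\frac{1+\e\,U\cdot p}{\sqrt{1-p_0^2}\,\sqrt{1-\e^2|U|^2}},\qquad
\frac{\Gamma_0}{\eta_0}=\frac{1-\e^2|U|^2}{1-\e|U|^2}\cdot\frac{1+U\cdot p}{1+\e\,U\cdot p}.
\]
If $U\cdot p\ge0$, this contradicts the choice of $p_0$.
\smallskip

\emph{Step 2: a vector which detects the failure of (ii).}
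Identify $y$ with $e^{iy/b}\in S^1\subset\R^2$. Let $K_+$ and $K_-$ be the subsets of $S^1$ where $r^{p,\e}$ is maximal and minimal. Let $\mathcal O$ be the set of $(p,\e)$ for which some $\nu\in\R^2$ satisfies
\be\label{eq:sep}
\min_{z\in K_+}\nu\cdot z>\max_{z\in K_-}\nu\cdot z .
\ee
Such vectors $\nu$ form a convex cone, and each of them satisfies \eqref{eq:sep} for all nearby parameters as well. So $\mathcal O$ is relatively open, and a partition of unity gives a continuous choice of a unit vector $\nu$ on $\mathcal O$. We multiply it by a continuous function which is positive exactly on $\mathcal O$. This gives a continuous map $\nu(p,\e)$ which satisfies \eqref{eq:sep} on $\mathcal O$ and vanishes elsewhere.

Outside $\mathcal O$, property (ii) holds. Indeed, if $r$ is not constant, then $K_\pm$ are disjoint compact sets which no chord separates. So there are four points in cyclic order lying alternately in $K_+$ and $K_-$.
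\smallskip

\emph{Step 3: the fixed point.}
For $z$ in the closed unit disc let
\[
\varpi_z:=(1-|z|)\frac{dy}{2\pi b}+|z|\,\delta_{z/|z|}.
\]
On the compact convex set $\mathcal K:=\{|p|\le p_0\}\times[0,1]\times\{|z|\le1\}$ consider the continuous field
\[
V(p,\e,z):=\Big(\int U^{p,\e}\,d\varpi_z,\ \ \partial_tJ_t(U^{p,\e})\big|_{t=\e},\ \ -\nu(p,\e)\Big).
\]
Apply Brouwer's theorem to $\mathrm{id}+V$ followed by the nearest point projection onto $\mathcal K$. At a fixed point, each component of $V$ lies in the outer normal cone of the corresponding factor.

By Step 1 the first component vanishes, which gives (i). Since $\partial_tJ_t<0$ at $t=1$, the second component gives $\e<1$ and (iii). If $\nu\ne0$, then $|z|=1$ and $\nu$ is a negative multiple of $z$. But then $U(z)=0$, so $r(z)=1$ and $z\in K_+$. This contradicts \eqref{eq:sep}. Hence $\nu=0$, and (ii) holds.
\end{proof}

\section{Minimization among profiles}\label{sec:1D}

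A \emph{profile} is a Lipschitz function $r$, on a compact interval or on a circle, with values in $(0,1]$ and such that $r'^2\le r^2(1-r^2)$ a.e. Equivalently, $r=\sin\theta$ with $\theta\in(0,\pi/2]$ Lipschitz and $|\theta'|\le r$; to see this, consider $\arcsin(sr)$ and let $s\uparrow1$. For $c\ge0$ we write
\[
q:=r^2,\qquad k:=\frac1{1+cq},\qquad f:=\sqrt{q(1-q)-r'^2},
\]
\[
L_c(r,r'):=k^2\big((1+c)q+c\,r'^2\big),\qquad \vartheta(r,r'):=\frac f{1-q},
\]
and we define
\[
E_c(r):=\int L_c\,dy,\qquad E(r):=\max_{c\ge0}E_c(r),\qquad\Theta(r):=\int\vartheta\,dy .
\]
The last quantity is used only when $\max r<1$. Note that $E_c$ is the expression \eqref{eq:J} with $M=r^2$ and $\e=c/(1+c)$. The maximum exists because $E_c\to0$ as $c\to\infty$.

We shall use two identities, both checked by differentiation. First, for a constant $\Omega$ and $\mathfrak h:=kf>0$,
\be\label{eq:Bel}
(1-r'\partial_{r'})(L_c-\Omega\vartheta)=c\,\mathfrak h^2+kq\Big(1-\frac\Omega{\mathfrak h}\Big).
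\ee
Second, let $r$ be smooth on $[0,\ell]$, with $r'=0$ at both ends and $r'\neq0$ on a dense set. Suppose that $\mathfrak h^2=\phi(q)$ along $r$, for a smooth function $\phi$. Then $rr''=q\frac d{dq}\big[q(1-q)-k^{-2}\phi(q)\big]$, and
\[
\partial_cL_c=k^3\big[(1-cq)r'^2+q(1-2q-cq)\big]=q\,\phi'(q)+(k^2rr')'.
\]
Hence
\be\label{eq:dc}
\partial_cE_c(r)=\int_0^\ell q\,\phi'(q)\,dy .
\ee

Let $r_b$ be the function $r$ of the torus $F_b$, restricted to $[0,\pi b/2]$ and starting at a maximum.

\begin{Prop}\label{prop:1D}
Let $b\ge1$. Let $\mathcal A_b$ be the set of profiles on intervals $[0,\ell]$, $\ell\ge\pi b/2$, such that either $\max r=1$ or $\Theta(r)\ge\pi/2$. Then
\[
8\pi E(r)\ge w(b)\qquad\text{for all }r\in\mathcal A_b .
\]
If $r$ is nonincreasing and equality holds, then $\ell=\pi b/2$ and $r=r_b$.
\end{Prop}

\begin{proof}
\emph{Existence of a minimizer.}
The profile $\sech y$ on $[0,\ell]$ belongs to $\mathcal A_b$. With $T=\tanh\ell$,
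\be\label{eq:sech}
E_c(\sech)=\int_0^T\frac{1+c+ct^2}{(1+c-ct^2)^2}\,dt=\frac T{1+c(1-T^2)} .
\ee
So $\inf_{\mathcal A_b}E\le\tanh(\pi b/2)<1$. Let $r_-$ and $r_+$ be the minimum and maximum of a profile, and take $c=1/(r_+r_-)$. From $L_c\ge|k'|$ and $L_c\ge k(1-k)$ we get
\be\label{eq:comp}
E(r)\ge\frac{r_+-r_-}{r_++r_-},\qquad E(r)\ge\frac{\ell\,r_+r_-}{(r_++r_-)^2}.
\ee
Thus $r_+/r_-$ and $\ell$ are bounded along a minimizing sequence. Since $\Theta\le\ell r_+/\sqrt{1-r_+^2}$, both $r_+$ and $r_-$ stay away from $0$. A subsequence converges to a profile, uniformly and weakly-$*$ in $W^{1,\infty}$. Each $E_c$ is lower semicontinuous, by convexity in $r'$. If the limit has maximum less than $1$, then $\Theta$ is upper semicontinuous, by concavity in $r'$. So a minimizer exists. By Lemma \ref{lem:rearr} with $n=1$, there is a nonincreasing one.

Now let $r$ be any nonincreasing minimizer. For $0<s<1$ the function $sr$ is a profile, and
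\be\label{eq:scale}
E_c(sr)=E_{cs^2}(r)-(1-s^2)\int_0^\ell\frac{q\,dy}{(1+cs^2q)^2}.
\ee
Hence $E(sr)<E(r)$. So $sr\notin\mathcal A_b$, that is,
\be\label{eq:Ths}
\Theta(sr)=\int_0^\ell\frac{s\sqrt{f^2+(1-s^2)q^2}}{1-s^2q}\,dy<\frac\pi2\qquad(0<s<1).
\ee

\emph{Case I: $r(0)=1$.}
We show that this cannot happen. The inequality $|\theta'|\le\sin\theta$ gives $r(y)\ge\sech y$. So for every $y_0\in(0,\ell)$ the interval $[0,y_0]$ contributes to \eqref{eq:Ths} at least
\[
\int_0^{y_0}\frac{s\sqrt{1-s^2}\,\sech^2y}{1-s^2\sech^2y}\,dy=\arctan\frac{s\tanh y_0}{\sqrt{1-s^2}},
\]
which tends to $\pi/2$ as $s\uparrow1$. The contribution of $[y_0,\ell]$ must then tend to $0$. By Fatou's lemma, $r<1$ and $f=0$ a.e. Hence $r=\sech y$ and $E(r)=T=\tanh\ell$.

For small $\delta>0$ put $t=\frac54\delta\cosh\ell$ and consider the profile
\[
\tilde r(y):=\sqrt{1-\delta^2}\,\sech\big(y-\tfrac12(y-\ell+t)_+\big).
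\]
Splitting the integrals at $\ell-t$, we find
\begin{align*}
\Theta(\tilde r)&=\frac\pi2+\Big(\frac{5\sqrt3}8-1\Big)\frac\delta T+O(\delta^2),\\
E_0(\tilde r)&=(1-\delta^2)\big[2\tanh(\ell-\tfrac t2)-\tanh(\ell-t)\big]=T\Big(1-\frac7{32}\delta^2\Big)+O(\delta^3).
\end{align*}
As $5\sqrt3>8$, we have $\tilde r\in\mathcal A_b$. Moreover $\tilde r\to r$ in $W^{1,2}$ as $\delta\to0$, so \eqref{eq:sech} gives $\partial_cE_c(\tilde r)<0$ at $c=0$. By Lemma \ref{lem:uni}, $E(\tilde r)=E_0(\tilde r)<E(r)$, a contradiction.
\smallskip

\emph{Case II: $r(0)<1$.}
Letting $s\uparrow1$ in \eqref{eq:Ths} gives $\Theta(r)=\pi/2$. Also $1/f\in L^1$. Otherwise Fatou's lemma would give $(\Theta(sr)-\Theta(r))/(1-s)\to+\infty$, against \eqref{eq:Ths}.

Since $E(r)<1$, Lemma \ref{lem:uni} shows that $E(r)=E_c(r)$ for exactly one $c$, which we now fix. The functional $E$ is a maximum of smooth functionals over the compact set $\e\in[0,1]$, and the maximizer is unique. Hence $E(r+t\varphi)=E(r)+t\,\delta E_c(\varphi)+o(t)$ for every Lipschitz $\varphi$. Define
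\[
\delta\Theta(\varphi):=\int_0^\ell(\vartheta_r\,\varphi+\vartheta_{r'}\,\varphi')\,dy .
\]
Its coefficients are $O(1/f)$, and so they are integrable.

We claim that no Lipschitz $\varphi$ has both $\delta E_c(\varphi)<0$ and $\delta\Theta(\varphi)>0$. Given such a $\varphi$, keep $\varphi(0)$ and replace $\varphi'$ by $-Kr'$ on the set $\{f<\sigma\}$. As $\sigma\to0$ the measure of this set tends to $0$, and $r'^2$ is bounded away from $0$ on it. So for $K$ large and then $\sigma$ small, both strict inequalities persist, and the first variation $(2r-4r^3)\varphi-2r'\varphi'$ of $f^2$ is at least $1$ on $\{f<\sigma\}$. Then $r+t\varphi$ is a profile for small $t>0$. The difference quotients of $f$ are $O(1/f)$, so dominated convergence gives $\Theta(r+t\varphi)>\pi/2$. This contradicts minimality and proves the claim.

By linearity, there are $\alpha,\Omega\ge0$, not both zero, with $\alpha\,\delta E_c=\Omega\,\delta\Theta$. By \eqref{eq:scale} and $c\,\partial_cE_c(r)=0$, we have $\delta E_c(\varphi)>0$ for $\varphi=r$. Hence $\Omega>0$. The momentum
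\[
\partial_{r'}(\alpha L_c-\Omega\vartheta)=r'\Big(2\alpha ck^2+\frac\Omega{(1-q)f}\Big)
\]
is then absolutely continuous and vanishes at both ends. As a function of $r'$, it is a diffeomorphism from $\{f>0\}$ onto $\R$. It follows that $f>0$ on $[0,\ell]$, that $r$ is a smooth solution of a regular autonomous second order equation, and that $r'(0)=r'(\ell)=0$.

Set $b':=2\ell/\pi\ge b$. If $r$ is constant, then $\Theta=\pi/2$ gives $q=1/(1+b'^2)$. The maximum of $E_c$ is attained at $c=b'^2-1$, and
\be\label{eq:const}
8\pi E(r)=\pi^2(b'+1/b').
\ee

Suppose that $r$ is not constant. Then $r'\ne0$ on a dense set, and $q$ decreases from $q_+$ to $q_-<q_+$. If $\alpha=0$, conservation of energy says that $f=Cq$ for a constant $C$. Then $r'^2=q(1-(1+C^2)q)$, which cannot vanish at both $q_+$ and $q_-$. So we may take $\alpha=1$. By \eqref{eq:Bel}, for a constant $\mu$,
\be\label{eq:first}
c\,\mathfrak h^2+\frac q{1+cq}\Big(1-\frac\Omega{\mathfrak h}\Big)=\mu .
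\ee

If $c=0$, this reads $f=\Omega q/(q-\mu)$. Hence
\[
q'^2=\frac{4f^2}{\Omega^2}P(q),\qquad P(q):=(1-q)(q-\mu)^2-\Omega^2q .
\]
The cubic $P$ vanishes at $q_\pm$ and is nonnegative between them. So $P=(q_+-q)(q-q_-)(q-q_0)$ with $q_0\le q_-$. Evaluating at $q=1$ gives $\Omega^2=(1-q_+)(1-q_-)(1-q_0)$. Therefore
\[
\Theta(r)\ge\int_{q_-}^{q_+}\frac{\Omega\,dq}{2(1-q)\sqrt{P(q)}}>\int_{q_-}^{q_+}\frac{\sqrt{(1-q_+)(1-q_-)}\;dq}{2(1-q)\sqrt{(q_+-q)(q-q_-)}}=\frac\pi2,
\]
a contradiction.

Hence $c>0$ and $\partial_cE_c(r)=0$. The left side of \eqref{eq:first} has positive derivative in $\mathfrak h$, so \eqref{eq:first} defines $\mathfrak h$ as a smooth function of $q$. The derivative $d\mathfrak h/dq$ has the sign of $\Omega-\mathfrak h$, which is the sign of the constant $c\Omega^2-\mu$. By \eqref{eq:dc} this constant is zero, so $\mathfrak h\equiv\Omega$. This is equation \eqref{eq:Del} with $h=\Omega$ and $\psi'=\vartheta$. The interval $[0,\ell]$ is a half period, over which $\psi$ increases by $\pi/2$. By Proposition \ref{prop:Del}, $b'>\sqrt3$ and $r=r_{b'}$. By \eqref{eq:wE} below, $8\pi E(r)=w(b')$.
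\smallskip

We have shown that for a nonincreasing minimizer either \eqref{eq:const} holds with $r$ constant, or $r=r_{b'}$ and $8\pi E(r)=w(b')$. By Proposition \ref{prop:Del}, in both cases $8\pi E(r)\ge w(b)$, with equality only if $b'=b$ and $r=r_b$.
\end{proof}

\begin{Rm}\label{rem:8pi}
Testing with \eqref{eq:sech} gives $w(b)\le8\pi\tanh(\pi b/2)<8\pi$. For $b>\sqrt3$, formulas \eqref{eq:dc} and \eqref{eq:wE} and Lemma \ref{lem:uni} then give $8\pi E(r_b)=w(b)$. By \eqref{eq:comp}, it follows that $w(b)\to8\pi$ as $b\to\infty$.
\end{Rm}

\section{Lower bounds and rigidity}\label{sec:proofs}

\subsection{The Willmore energy: proof of Theorem \ref{thm:W}}

Assume that $W\le w(b)$. We must show that equality holds and that the immersion is $F_b$. Choose the gauge, $\e$ and $U$ as in Proposition \ref{prop:gauge}.
\smallskip

\emph{Reduction 1: $\e$ is a maximum point.}
By \eqref{eq:av} and Remark \ref{rem:8pi}, $J_\e(U)<4$. By (ii), (iii) and Lemma \ref{lem:uni} with $n=4$,
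\[
W\ge2\pi J_\e(U)=2\pi\max_{t\in[0,1]}J_t(U).
\]

\emph{Reduction 2: the radius is a profile.}
Change parameter by $d\tilde y=(\sqrt M/r)\,dy\ge dy$, and denote $d/d\tilde y$ by a dot. The new period is $2\pi b'$ with $b'\ge b$, and $b'=b$ only if $M\equiv r^2$. We have $|\dot U|^2+\dot r^2\le r^2$, so $r$ is a profile in the new parameter. Moreover $M\,dy\ge r^2d\tilde y$ and $r'^2dy\ge\dot r^2d\tilde y$. Hence $\max_tJ_t(U)\ge E(r)$.

Suppose that $\max r<1$, and let $\omega:=U/|U|$. The bound on $|\dot U|^2+\dot r^2$ is equivalent to $|\dot\omega|\le\vartheta(r,\dot r)$. We claim that
\be\label{eq:angle}
\Theta(r)\ge\operatorname{length}(\om\relax)\ge2\pi ,
\ee
and that $\omega$ is a great circle if its length is $2\pi$. We follow Horn \cite{Horn}. Suppose that the length is at most $2\pi$. Take any point $P$ of $\omega$, and let $Q$ be the point halfway around. The distances from any point of $\omega$ to $P$ and to $Q$ add up to at most $\pi$, so $\omega\cdot(P+Q)\ge0$. By (i) this function vanishes identically. Evaluating it at $P$ gives $Q=-P$. So every half of $\omega$ is a great semicircle, which proves the claim.
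\smallskip

\emph{Reduction 3: the profile is monotone.}
By (ii), Lemma \ref{lem:rearr} applies with $n=4$. It gives a nonincreasing profile $r^*$ on $[0,\pi b'/2]$, which belongs to $\mathcal A_b$ by \eqref{eq:angle}. Proposition \ref{prop:1D} now yields
\be\label{eq:chain}
W\ge2\pi J_\e(U)\ge2\pi E(r)\ge8\pi E(r^*)\ge w(b).
\ee
This proves \eqref{eq:main}.
\smallskip

We turn to rigidity. All the inequalities in \eqref{eq:chain} are equalities. So $b'=b$, $M\equiv r^2$ and $r^*=r_b$. In particular $\max r<1$ and $4\Theta(r^*)=2\pi$. Thus equality holds in \eqref{eq:angle}, and also in the inequality for $\Theta$ of Lemma \ref{lem:rearr}.

If $b\le\sqrt3$, then $r$ is the constant $r_b$. If $b>\sqrt3$, then $r$ satisfies the first equation in \eqref{eq:Del}. Its level sets are null, so $r'\neq0$ a.e. Being smooth, $r$ then solves the differentiated equation everywhere, and it is a translate of the radius function of $F_b$.

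In both cases $\omega$ runs once around a great circle with speed $\vartheta=\psi'$. So $U=\sqrt{1-r^2}\,e^{i\psi}$ in a fixed plane, and $|U'|^2+r'^2=r^2$. The last part of Proposition \ref{prop:av} shows that $a=0$ and that $F=F_b$ up to a translation and an isometry of $S^m$. The converse is the M\"obius invariance of $W$.\hfill$\Box$

\subsection{The frame energy: proof of Theorem \ref{thm:F}}

As in \cite{MR}, we apply the Fenchel--Borsuk inequality (a closed curve in $\R^m$ has total curvature at least $2\pi$ \cite{Fen}, \cite{Bor}) to closed straight lines of $\Sigma_{a,b}$. The gain comes from using three lattice directions instead of two. We may assume that $0\le a\le1/2$. Then $s\le1/4$ and $b^2\ge1-s$, so $s/b^2\le1/3$.

Now let $e^\la=|\bP_x|$. Let $A$ be $e^{-\la}$ times the normal part of the Hessian of $\bP$. All norms and scalar products below are those of $L^2$ for the normalized flat measure. Gauss--Bonnet gives $(A_{11},A_{22})=\|A_{12}\|^2$. The form $\bbe_1\cdot d\bbe_2$ differs from $\pm*d\la$ by a closed form, which vanishes only for constant rotations of the coordinate frame. Hence
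\be\label{eq:WA}
W=\pi^2b\big(\|A_{11}\|^2+2\|A_{12}\|^2+\|A_{22}\|^2\big),\qquad\F_T\ge2\pi^2b\,\|\nabla\la\|^2 .
\ee

Let $2\pi v$ be a period of $\bP$. The derivative $\partial_v(e^{-\la}\partial_v\bP)$ has normal part $A(v,v)$, and its tangential part has length $|v|\,|v\wedge\nabla\la|$. The Fenchel--Borsuk and Cauchy--Schwarz inequalities give
\be\label{eq:Fen}
\|A(v,v)\|^2+|v|^2\|v\wedge\nabla\la\|^2\ge|v|^2 .
\ee
For $v=(1,0)$ this reads
\be\label{eq:Fen1}
\|A_{11}\|^2+\|\la_y\|^2\ge1 .
\ee
Next average \eqref{eq:Fen} over $v=(t,b)$, with $t=a$ of weight $1-a$ and $t=a-1$ of weight $a$. The first four moments of $t$ are $0$, $s$, $m_3=s(2a-1)$ and $m_4=s(1-3s)$. Dividing by $b^4$, we obtain
\begin{multline}\label{eq:Fen2}
\|A_{22}\|^2+\frac{6s}{b^2}\|A_{12}\|^2+\frac{4m_3}{b^3}(A_{11},A_{12})+\frac{m_4}{b^4}\|A_{11}\|^2\\
+\Big(1+\frac s{b^2}\Big)\|\la_x\|^2-\frac{2m_3}{b^3}(\la_x,\la_y)+\Big(\frac s{b^2}+\frac{m_4}{b^4}\Big)\|\la_y\|^2\ge\frac1{b^2}+\frac s{b^4}.
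\end{multline}
Since $m_3^2=s^2(1-4s)$,
\[
\frac{4m_3}{b^3}(A_{11},A_{12})\le\frac{2s^2}{b^4}\|A_{11}\|^2+\frac{2(1-4s)}{b^2}\|A_{12}\|^2 .
\]
After this substitution, the coefficient of $\|A_{12}\|^2$ in \eqref{eq:Fen2} is $2(1-s)/b^2\le2$, and that of $\|A_{11}\|^2$ is $s(1-s)/b^4<1$. Add $1-s(1-s)/b^4$ times \eqref{eq:Fen1}. The terms in $\la$ then total at most
\[
\Big(1+\frac s{b^2}+\frac{|m_3|}{b^3}\Big)\|\nabla\la\|^2\le\frac53\|\nabla\la\|^2 .
\]
Thus
\[
\|A_{11}\|^2+2\|A_{12}\|^2+\|A_{22}\|^2+\frac53\|\nabla\la\|^2\ge1+\frac1{b^2}+\frac{s^2}{b^4}.
\]
Together with \eqref{eq:split} and \eqref{eq:WA}, this proves \eqref{eq:F}.

If $\F=\pi^2(b+1/b)$, then $a=0$ and $\F_T=0$. So $\bbe$ is a constant rotation of the coordinate frame, and $\la=0$ after a dilation. By \eqref{eq:Fen}, $\|\bP_{xx}\|^2\ge1$ and $\|\bP_{yy}\|^2\ge b^{-2}$. By \eqref{eq:WA}, both are equalities and $\bP_{xy}=0$. So $\bP=\gamma_1(x)+\gamma_2(y)$, where $\gamma_1,\gamma_2$ are closed unit speed curves in orthogonal subspaces. The equality case of Wirtinger's inequality makes them circles of radii $1$ and $b$. The converse is a direct computation.\hfill$\Box$

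\section{Appendices}

\subsection{Appendix A: the 2-lobed Delaunay tori}

\begin{proof}[Proof of Proposition \ref{prop:Del}]
In \eqref{eq:Del} set $X=(1-r^2)/(1+cr^2)$ and $j=h\sqrt{1+c}$. The equations become
\[
X'^2=\frac{4\,(X(1-X)-j^2)}{(1+c)\,G(X)^2},\qquad\psi'=\frac hX,\qquad G(X):=\frac1{\sqrt{(1-X)(1+cX)}}.
\]
Nonconstant solutions exist exactly for $0<j<1/2$, and they are periodic. Write $X=\frac12+\sqrt{\frac14-j^2}\,\cos\varphi$. The half period $\ell$ and the corresponding increment $\Theta$ of $\psi$ are
\[
\ell=\frac{\sqrt{1+c}}2\int_0^\pi G\,d\varphi,\qquad\Theta=\frac j2\int_0^\pi\frac GX\,d\varphi .
\]
For $t\ge0$ we have
\be\label{eq:int}
\int_0^\pi\frac{d\varphi}{t+X}=\int_0^\pi\frac{d\varphi}{1+t-X}=\frac\pi{\sqrt{t^2+t+j^2}}.
\ee
So the closing condition $\Theta=\pi/2$ is equivalent to
\[
I(c,j):=\int_0^\pi\frac{G(X)-1}X\,d\varphi=0 .
\]
Clearly $\partial_cI<0$, $I(0,j)>0$, and $I<0$ for large $c$. There is thus a unique solution $c=c(j)$. It is smooth on $(0,1/2)$, and extends continuously with $c(1/2)=2$.

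The function $G$ is holomorphic outside $(-\infty,-1/c]\cup[1,\infty)$ and decays at infinity. Cauchy's formula gives
\[
G(X)=\frac1\pi\int_0^\infty\frac{|G(1+t)|}{1+t-X}\,dt+\frac1\pi\int_{1/c}^\infty\frac{|G(-t)|}{t+X}\,dt .
\]
Subtracting $G(0)=1$ and using \eqref{eq:int}, we find
\[
I=\int_0^\infty\frac{\chi(t)\,dt}{\sqrt{t(1+t)}\sqrt{t^2+t+j^2}},\qquad
\chi(t)=\frac1{\sqrt{(1+t)(1+c+ct)}}-\frac{\mathbf 1_{\{t>1/c\}}}{\sqrt{t(ct-1)}}.
\]
Here $\chi>0$ for $t<1/c$ and $\chi<0$ for $t>1/c$. Differentiation in $j$ multiplies the integrand by $-j/(t^2+t+j^2)$, which increases with $t$. So $\partial_jI<0$ wherever $I=0$, and therefore $c'(j)<0$.

Next, $\partial_c\ell>0$ because $X<1$, and $\partial_j\ell<0$ because $G$ is strictly convex. Hence $b=2\ell/\pi$ has negative derivative in $j$ along $c=c(j)$. It tends to $\infty$ as $j\to0$, since $\ell\ge\frac12\int_0^\pi(1-X)^{-1/2}d\varphi$. As $j\to1/2$ we have $b\to\sqrt3$, $r\to1/2$ and $ch\to1/\sqrt3$. This proves existence and uniqueness.

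Along \eqref{eq:Del} one has $L_c=(1+c^2h^2)r^2+(ck\,rr')'$. Consequently
\be\label{eq:wE}
w(b)=8\pi\int_0^\ell(1+c^2h^2)\,r_b^2\,dy=8\pi E_c(r_b).
\ee
In particular $w$ is continuous at $\sqrt3$.

Since $\mathfrak h\equiv h$, formula \eqref{eq:dc} gives $\partial_cE_c(r_b)=0$. Formula \eqref{eq:Bel} shows that $r_b$ is an extremal of $L_c-h\vartheta$. At the ends of $[0,\ell]$ this Lagrangian has value $ch^2$ and zero momentum. As $\Theta$ is constant along the family, the first variation formula gives $dw=8\pi ch^2\,d\ell$. Thus
\[
0<w'(b)=\frac{4\pi^2j^2c}{1+c}<\pi^2\Big(1-\frac1{1+c}\Big).
\]
Finally, $(G-1)/X$ is increasing in $X$, by convexity, and has zero integral. Multiplying it by $X$ makes the integral positive. So $\int_0^\pi G\,d\varphi>\pi$, that is, $b^2>1+c$. Hence $w'(b)<\pi^2(1-b^{-2})$, and integrating from $\sqrt3$ gives $w(b)<\pi^2(b+1/b)$.
\end{proof}

\subsection{Appendix B: stationary parameters are maximum points}

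The next lemma applies to $J_\e(U)$, and also, with $M=r^2$, to $E_c(r)$.

\begin{Lm}\label{lem:uni}
On a compact interval or a circle, let $\theta$ be Lipschitz with values in $(0,\pi/2]$, and suppose that $r=\sin\theta$ covers its range $n$ times. Let $M\ge\max\{r^2,\theta'^2\}$ be bounded, and define $J_\e$ by the formula \eqref{eq:J}. If $\e_0$ is stationary and $J_{\e_0}\le n$, then $J_\e<J_{\e_0}$ for all $\e\in[0,1]\setminus\{\e_0\}$.
\end{Lm}

\begin{proof}
Put $\gamma=J_{\e_0}>0$ and $u=\cos\theta$. Let $[u_-,u_+]\subset[0,1)$ be the range of $u$. We may assume $u_+>0$, since otherwise $J_\e=(1-\e)J_0$. Expanding the denominator,
\[
\frac{J_\e-\gamma}{1-\e}=\sum_{i\ge0}d_i\e^i,\qquad d_i:=\int u^{2i}\big((i+1)M+i\,\theta'^2\big)\,dy-\gamma .
\]
Let $\sigma_1$ be the image under $u$ of the measure $\frac12(M+\theta'^2)\,dy$. Let $\sigma_2$ be the image of $\frac12(M-\theta'^2)\,dy\,dv$ under $(y,v)\mapsto v\,u(y)$, $v\in[0,1]$. Then
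\[
\frac{d_i}{2i+1}=\int_{[0,1]}t^{2i}\,d\sigma(t),\qquad\sigma:=\sigma_1+\sigma_2-\gamma\,dt .
\]
We have $\frac12(M+\theta'^2)\ge r|\theta'|=|u'|$. By the area formula, $\sigma\ge(n-\gamma)\,dt\ge0$ on $[u_-,u_+]$. On $(u_+,1]$ we have $\sigma=-\gamma\,dt$. On $[0,u_-)$ the measure $\sigma$ is a constant multiple of $dt$. So, with $t_0=0$ or $t_0=u_-$, we have $\sigma\le0$ on $[0,t_0)$ and $\sigma\ge0$ on $[t_0,u_+]$.

Let $i_1<i_2<i_3$. There are $\alpha_1,\alpha_3\ge0$ such that $t^{2i_2}-\alpha_1t^{2i_1}-\alpha_3t^{2i_3}$ is nonpositive on $[0,t_0)$, nonnegative on $[t_0,u_+]$ and negative on $(u_+,1]$. Indeed, $t^{2(i_2-i_1)}$ is a strictly concave increasing function of $t^{2(i_3-i_1)}$, and we take its chord, or tangent, through $t_0$ and $u_+$. Integrating against $\sigma$, we see that
\be\label{eq:pattern}
d_{i_1}\ge0\ \text{ and }\ d_{i_3}\ge0\quad\Longrightarrow\quad d_{i_2}>0 .
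\ee

If $\e_0=0$, then $d_0=0$ and $d_1\le0$. So $d_i<0$ for all $i\ge2$, and we are done. If $\e_0>0$, it is a multiple zero of $\sum d_i\e^i$. By Descartes' rule for power series \cite[Part V, Chapter 1]{PS}, the number of zeros in $(0,1)$, counted with multiplicity, is at most the number of sign changes of $(d_i)$. By \eqref{eq:pattern} there are at most two sign changes, and if there are two then $d_0<0$. So the series is negative at $0$, and its only zero in $(0,1)$ is a double zero at $\e_0$.
\end{proof}

\subsection{Appendix C: rearrangement with multiplicity}

The last lemma is a version of a classical inequality; compare \cite{Du}.

\begin{Lm}\label{lem:rearr}
Let $r$ be a profile on an interval or circle of length $n\ell$ which covers its range $n$ times. Let $r^*$ be the nonincreasing function on $[0,\ell]$ with $n|\{r^*>t\}|=|\{r>t\}|$ for all $t$. Then $r^*$ is a profile with the same range, and $nE_c(r^*)\le E_c(r)$ for all $c\ge0$. If $\max r<1$, then $n\Theta(r^*)\ge\Theta(r)$. In case of equality here, $|r'|$ is a.e.\ the same function of $r$ as $|(r^*)'|$ is of $r^*$.
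\end{Lm}

\begin{proof}
Let $\mathfrak m$ be the image of $dy/n$ under $r$, which is also the image of $dy$ under $r^*$. Let $v(t)\le t\sqrt{1-t^2}$ be the conditional mean of $|r'|$ given $r=t$. By the area formula, $v\,\mathfrak m\ge dt$ on the range of $r$. In particular $\mathfrak m\ge dt$ there, so $r^*$ is Lipschitz.

Since $r^*$ is monotone, $|(r^*)'|=v^*(r^*)$ a.e.\ for a function $v^*$ with $v^*\mathfrak m=dt$. Thus $v^*\le v$, and $r^*$ is a profile. Now $L_c$ is convex and nondecreasing in $|r'|$, while $\vartheta$ is strictly concave and strictly decreasing in $|r'|$. The remaining assertions follow from Jensen's inequality, conditioned on $r$.
\end{proof}

\end{document}
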